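\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\ins}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\link}{\mathrm{link}}
\newcommand{\genus}{\mathrm{genus}}
\newcommand{\inte}{\operatorname{int}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{oqn}[thm]{Question}

\title{Counting non-generic singularities in mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in a foliation by closed surfaces of genus $g$ in $\R^3$, at most $g$ leaves develop a singularity other than a sphere or a cylinder under mean curvature flow. This bound is sharp. Moreover, the exceptional set in Huisken's genericity conjecture is exactly a union of $g$ Lipschitz hypersurfaces. As applications, the level set flow of a Morse function has only finitely many fat levels, and mean curvature flow is well-posed for every knotted torus.
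\end{abstract}

\maketitle

\section{Introduction}

A closed surface in $\R^3$ that moves by mean curvature flow (MCF) becomes singular in finite time. The level set flow of Evans-Spruck \cite{ES} and Chen-Giga-Goto \cite{CGG} continues it past singularities, but may develop an interior. This is called \emph{fattening}, and it means that the evolution is not unique. Ilmanen-White \cite{IW} proved that some smooth surfaces of large genus do fatten. On the other hand, by Hershkovits-White \cite{HW} and Choi-Haslhofer-Hershkovits \cite{CHH}, there is no fattening if all singularities are modeled on round spheres and cylinders.

Huisken conjectured that this is the typical situation. Following the work of Colding-Minicozzi \cite{CM12}, the conjecture was proved in $\R^3$ by Chodosh-Choi-Mantoulidis-Schulze \cite{CCMS,CCS,CCMS2} together with the multiplicity one theorem of Bamler-Kleiner \cite{BK}: the surfaces whose flows have only such singularities form an open dense set. In genus zero there are no exceptions at all \cite{Br,BK}. In genus one, Chu-Sun \cite{CS} showed that certain paths of tori must contain an exception.

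These results leave open what the exceptional set is. How often can a family of surfaces meet it? Is it a hypersurface? Does any isotopy class of positive genus avoid it? In this paper we answer these questions.

Let us fix some terminology. A \emph{surface} $M$ is closed, smooth and embedded in $\R^3$, and $K$ denotes the compact region with $\partial K=M$. If $M$ is disconnected, its genus is the sum over its components. For a point $X$ of the flow of $M$, no later than the time at which fattening begins, let $\gamma(X)$ be the least genus of a tangent flow at $X$. Put
\[
\Gamma(M):=\sum_X\gamma(X).
\]
We call $M$ \emph{generic} if $\Gamma(M)=0$. Equivalently, its flow never fattens and has only multiplicity one spherical and cylindrical singularities (see \S\ref{ss_reg}). A \emph{monotone family} is a smooth isotopy of surfaces $\{M^s\}_{s\in[0,1]}$ with $K^s\subset\inte K^{s'}$ for $s<s'$. The leaves of a foliation are an example.

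Here is the heuristic picture. A thin handle of a surface is cut by the flow, while a thick handle has its hole closed up. Along a monotone family the handles only get thicker. So each handle can pass from the first fate to the second only once, and each unit of genus in a singularity should use up one such passage. Our main theorem confirms this.

\begin{thm}\label{thm_count}
Let $\{M^s\}_{s\in[0,1]}$ be a monotone family of surfaces of genus $g$. Then
\[
\sum_{s\in[0,1]}\Gamma(M^s)\le g.
\]
In particular, at most $g$ of the surfaces are non-generic, and at most $g$ of them fatten. For every $g$ there is a monotone family with exactly $g$ non-generic members.
\end{thm}

The next theorem describes the exceptional set itself. Let $\cS_g$ be the space of connected surfaces of genus $g$, with the $C^\infty$ topology. We write $M_f$ for the graph of a function $f$ over $M$ in the direction of the outward normal.

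\begin{thm}\label{thm_walls}
The set of non-generic surfaces in $\cS_g$ is the union of $g$ non-empty closed sets $\cW_1,\dots,\cW_g$ with the following properties.
\begin{enumerate}
\item $\cS_g\setminus\cW_j$ is the disjoint union of two open sets, and $\cW_j$ is the boundary of each of them.
\item For each $M\in\cW_j$ there are $\eta>0$ and a function $c$ on $\{h\in C^\infty(M):\|h\|_\infty<\eta\}$ with
\[
|c(h)-c(h')|\le\|h-h'\|_\infty,
\]
such that for $|s|<2\eta$ we have $M_{h+s}\in\cW_j$ if and only if $s=c(h)$.
\item A monotone family meets $\cW_j$ at most once.
\end{enumerate}
\end{thm}

Restricting to functions $h$ of mean zero displays $\cW_j$ locally as a Lipschitz graph over a hyperplane. Thus the exceptional set has codimension exactly one near each of its points.

Let us compare these theorems with earlier work. For a \emph{single} inner or outer flow, the number of non-generic singular points is at most the genus \cite[Theorem 1.9]{BK}, and this rests on the genus drop results of \cite{CCMS,CCS}. Theorem \ref{thm_count} gives the same bound for all the flows of a foliation taken together. Near a closed self-shrinker, the dynamics was studied by Colding-Minicozzi \cite{CM19}, and Lin-Sun \cite{LS} observed that inward and outward perturbations pinch on opposite sides. Theorem \ref{thm_walls} is a global statement of this kind, valid for every non-generic surface. The interpolation arguments of \cite{CS,IW,HMW1} show that particular families contain at least one exception. To our knowledge, no finite upper bound for families has appeared before. The recent work \cite{DHS} refines genericity in another direction, by making the number of singularities of a generic flow finite.

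Since Theorem \ref{thm_count} will be proved by homological arguments, genericity turns out to be stable with no control on derivatives.

\begin{cor}\label{cor_sandwich}
Let $\{M^s\}_{s\in[0,1]}$ be a monotone family of generic surfaces of genus $g$. If $M$ is any surface with $K^0\subset K\subset K^1$, then $\Gamma(M)\le\genus(M)-g$. In particular, $M$ is generic if it has genus $g$.
\end{cor}

\begin{cor}\label{cor_porous}
Let $M$ have genus $g$, and suppose that its normal exponential map embeds $M\times[-\eta,\eta]$. Then there is an open interval $I\subset(-\eta,\eta)$ of length $2\eta/(g+1)$ such that $M_f$ is generic for every smooth $f:M\to I$.
\end{cor}

We now give two applications. It is classical that at most countably many levels of a solution of the level set equation can fatten (see \cite{ES} and \cite[\S 11]{Il}). For Morse initial data in $\R^3$ the number is finite.

\begin{thm}\label{thm_morse}
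Let $u_0:\R^3\to\R$ be a Morse function with finitely many critical points and $u_0\to\infty$ at infinity. Suppose that it has $m_0$ critical points of index $0$ and $m_1$ of index $1$. Then
\[
\sum_{s\ \mathrm{regular}}\Gamma(\{u_0=s\})\le m_1-m_0+1,
\]
and each value of the right side is attained by some $u_0$. In particular, only finitely many level sets of $u_0$ fatten.
\end{thm}

The second application extends the well-posedness theorem for spheres \cite[Corollary 1.3]{BK} to surfaces of positive genus. A torus is \emph{knotted} if at least one of its two sides in $S^3=\R^3\cup\{\infty\}$ is not a solid torus.

\begin{thm}\label{thm_knot}
Every knotted torus in $\R^3$ is generic. That is, its level set flow does not fatten and has only spherical and cylindrical singularities.
\end{thm}

The hypothesis cannot be dropped, since Angenent's shrinking torus \cite{An} is not generic. Theorem \ref{thm_knot} is related to the unknottedness theorems for self-shrinkers of Mramor-Wang \cite{MW} and Mramor \cite{Mr}. We do not use them, and we need no hypothesis on the ends of the tangent flows.

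\subsection{Main ideas: the homology defect}

The key idea is taken from Chu-Sun \cite{CS}, who build on White \cite{W95}. They follow the first homology of the inside and of the outside of a surface through the complement of its spacetime track. They observe that two linked classes cannot both become trivial there. Interpolating between a flow in which one class dies and a flow in which the other does, they force a singularity of genus one.

We use the same mechanism to bound singularities from above. Let $p(M)$ and $q(M)$ be the dimensions of the spaces of inside and outside classes that become trivial. Linking gives $p+q\le g$. We study the \emph{homology defect}
\[
d(M):=g-p(M)-q(M),
\]
and prove three facts about it.
\begin{itemize}
\item Along a monotone family, $p$ is non-decreasing and increases by at least $d(M)$ across $M$ (Proposition \ref{prop_duality}).
\item $d(M)\ge\Gamma(M)$ (Proposition \ref{prop_lower}).
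\item $d(M)=0$ if $M$ is generic (Proposition \ref{prop_generic}).
\end{itemize}
The second fact is the crucial one. A singularity of positive genus contains small linked loops on the two sides of the surface. Carried back to time zero, they give classes that can never become trivial, because a chain bounded by one of them would have to pass through the singular point. This argument does not involve the instability of self-shrinkers or one-sided ancient flows.

\subsection{Outline of proofs}

Theorem \ref{thm_count} follows from the first two facts, since $0\le p\le g$. For Theorem \ref{thm_morse} the genus varies with the level, and we count inside the cycle space of the Morse graph of $u_0$ instead. The three facts together show that $M$ is generic if and only if $d(M)=0$. The wall $\cW_j$ of Theorem \ref{thm_walls} is then the place where $p$ passes from below $j$ to at least $j$. For Theorem \ref{thm_knot}, a non-generic torus has generic neighbors on both sides. One of them pinches inward and the other outward, so the torus is compressible on both sides.

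\subsection{Open questions}

Our results do not determine the least genus at which fattening occurs.

\begin{oqn}
Can an unknotted torus fatten?
\end{oqn}

\begin{oqn}
Is $d(M)=\Gamma(M)$ whenever the flow of $M$ does not fatten?
\end{oqn}

\begin{oqn}
Which isotopy classes of genus $g\ge2$ consist entirely of generic surfaces?
\end{oqn}

\subsection{Organization}

In \S\ref{s_prelim} we fix notation and state the results that we quote. In \S\ref{s_defect} we define the homology defect and establish its formal properties. In \S\ref{s_sing} we relate it to singularities. The main theorems are proved in \S\ref{s_proof}.

\section{Preliminaries}\label{s_prelim}

Homology has coefficients in $\Q$ unless we say otherwise.

\subsection{Setting and notations}

Let $M=\partial K$ be a surface. Let $u:\R^3\times[0,\infty)\to\R$ be the viscosity solution of the level set equation \cite{ES,CGG} whose initial value is the signed distance to $M$, negative in $\inte K$ and truncated from above at $1$. We set
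\[
\cM=\{u=0\},\qquad W_\ins=\{u<0\},\qquad W_\out=\{u>0\},
\]
and $\cK_\ins=\{u\le0\}$, $\cK_\out=\{u\ge0\}$. Their time slices are written $M(t)$, $W_\ins(t)$, $W_\out(t)$, $K_\ins(t)$ and $K_\out(t)$. The sets $W_\ins$ and $W_\out$ are relatively open in the half-space, and $\cK_\ins$ is compact. For small $|s|$, the corresponding sets for the parallel surface $M_s$ are obtained by replacing the level $0$ by the level $s$.

If $M'=\partial K'$ is another surface, the comparison principle gives
\begin{align}
K\subset K'&\ \Longrightarrow\ W_\ins\subset W'_\ins\ \text{ and }\ W'_\out\subset W_\out,\label{eq_comp}\\
K\subset\inte K'&\ \Longrightarrow\ \cK_\ins\subset W'_\ins.\label{eq_avoid}
\end{align}

\begin{thm}[White {\cite[Theorem 1]{W95}}]\label{thm_white}
Every loop in $W_\ins(\tau)\times\{\tau\}$ is homotopic, within $W_\ins\cap\{t\le\tau\}$, to a loop in $W_\ins(0)\times\{0\}$. The same holds for $W_\out$.
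\end{thm}

\subsection{Regularity up to the fattening time}\label{ss_reg}

Let $T(M)\in(0,\infty]$ be the infimum of the times at which $M(t)$ has non-empty interior.

\begin{thm}[Bamler-Kleiner {\cite[Theorems 1.1, 1.2 and 1.8]{BK}}]\label{thm_BK}
\hfill
\begin{enumerate}
\item For times $t\le T(M)$, the sets $\cM$, $\partial W_\ins$ and $\partial W_\out$ coincide.
\item Let $(x,t)\in\cM$ with $0<t\le T(M)$, and let $\tau_i\uparrow t$. Then a subsequence of $(t-\tau_i)^{-1/2}(M(\tau_i)-x)$ converges, locally smoothly and with multiplicity one, to a properly embedded self-shrinker of finite genus.
\end{enumerate}
\end{thm}

By (1), near a regular point before time $T(M)$, one side of the flow lies in $W_\ins$ and the other side lies in $W_\out$.

For $X=(x,t)$ as in (2), we define $\gamma(X)$ to be the least genus of a limit in (2), and $\Gamma(M)$ to be the sum of $\gamma(X)$ over all such $X$. We stop at $T(M)$ because the genus can increase along flows inside a fat region \cite{HMW2,Ch}.

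By Brendle \cite{Br}, a properly embedded self-shrinker of genus zero is a plane, a round sphere or a round cylinder. Such a tangent flow is unique \cite{CM15}. Hence $\gamma(X)=0$ exactly when $X$ is a regular point, a spherical singularity or a cylindrical singularity.

\subsection{MCF through cylindrical and spherical singularities}

We need three results about generic surfaces. The first is the mean convex neighborhood theorem together with its consequence for fattening.

\begin{thm}[{\cite{HW,CHH}, \cite[Theorems 1.17 and 1.19]{CHHW}}]\label{thm_mcn}
If $\Gamma(M)=0$, then $T(M)=\infty$. Moreover, each singular point has a neighborhood $B\times I$ in which one of the following holds:
\begin{itemize}
\item (inward case) $K_\ins(t_2)\cap B\subset W_\ins(t_1)$ for all $t_1<t_2$ in $I$;
\item (outward case) $K_\out(t_2)\cap B\subset W_\out(t_1)$ for all $t_1<t_2$ in $I$.
\end{itemize}
\end{thm}

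The other two results are used only for Theorem \ref{thm_knot}. A time is \emph{regular} if the flow has no singular point at that time.

\begin{thm}[Chu-Sun {\cite[Theorem 4.5 and Proposition 4.2]{CS}}]\label{thm_CS}
Let $M$ be generic, and suppose that some integral $1$-cycle in $W_\out(0)$ does not bound in $W_\out$. Then there are a regular time $t$, an embedded disk $D\subset K_\out(t)$ with $D\cap M(t)=\partial D$, and a $1$-cycle in $W_\out(t)$ whose intersection number with $D$ is not zero. The same holds with ``in'' in place of ``out''.
\end{thm}

In the language of \cite{CS}, the class of such a cycle \emph{terminates}, since otherwise it would descend to a time after extinction and would therefore bound. The cited results say that it then \emph{breaks} at a neck, and $D$ is a cross-section of that neck.

\begin{thm}[Daniels-Holgate \cite{DH}]\label{thm_DH}
Let $M$ be generic. Then there are mean curvature flows with surgery, starting from $M$, that converge to $\cM$ in the Hausdorff sense, and smoothly away from the singular set.
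\end{thm}

A flow with surgery is smooth except at finitely many times. At those times, necks are replaced by caps, and some components of high curvature, which enclose no other component, are discarded. We co-orient each surface by the normal pointing out of its compact region. These operations do not change the co-orientation of the part that remains. Consequently, if $t$ is a regular time, then the co-oriented surface $M(t)$ is obtained from $M$ by finitely many isotopies, compressions along disks, and deletions of components.

\subsection{Linking numbers}

If $M$ has genus $g$, then $H_1(W_\ins(0))$ and $H_1(W_\out(0))$ both have dimension $g$. By Alexander duality, the linking number is a perfect pairing between them. We write $\perp$ for annihilators with respect to this pairing.

\begin{lem}\label{lem_link}
Let $A$ and $B$ be $2$-chains in $\R^3\times[0,\tau]$ with disjoint supports. Suppose that $\partial A=a_0\times\{0\}-a_1\times\{\tau\}$ and $\partial B=b_0\times\{0\}-b_1\times\{\tau\}$. Then $\link(a_0,b_0)=\link(a_1,b_1)$. In particular, $\link(a_0,b_0)=0$ if $a_1=b_1=0$.
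\end{lem}

\begin{proof}
The linking number of two cycles in the boundary of a half-space of $\R^4$ is the intersection number of any two chains that they bound in the half-space. Choose such chains for $a_1$ and $b_1$ in $\{t\ge\tau\}$, and add them to $A$ and $B$. We obtain such chains for $a_0$ and $b_0$, with no new intersections.
\end{proof}

\section{Vanishing classes and the homology defect}\label{s_defect}

Nothing in this section uses the regularity of the flow.

\begin{defn}
Let $M$ be a surface of genus $g$. Its spaces of \emph{vanishing classes} are
\begin{align*}
P(M)&:=\ker\big(H_1(W_\ins(0))\to H_1(W_\ins)\big),\\
Q(M)&:=\ker\big(H_1(W_\out(0))\to H_1(W_\out)\big).
\end{align*}
Their dimensions are denoted by $p(M)$ and $q(M)$. The \emph{homology defect} of $M$ is $d(M):=g-p(M)-q(M)$.
\end{defn}

Since $W_\ins$ and $W_\out$ are disjoint, Lemma \ref{lem_link} gives $P(M)\subset Q(M)^\perp$. Therefore
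\begin{equation}\label{eq_defect}
d(M)=\dim\big(Q(M)^\perp/P(M)\big)\ge0 .
\end{equation}

\begin{lem}\label{lem_mono}
Suppose that $K\subset K'$. If $H_1(W_\ins(0))\to H_1(W'_\ins(0))$ is injective, then $p(M)\le p(M')$. If $H_1(W'_\out(0))\to H_1(W_\out(0))$ is injective, then $q(M')\le q(M)$.
\end{lem}

\begin{proof}
By \eqref{eq_comp}, these maps send $P(M)$ into $P(M')$ and $Q(M')$ into $Q(M)$.
\end{proof}

The next proposition says that the whole of $Q(M)^\perp$ vanishes as soon as the region is strictly enlarged.

\begin{prop}\label{prop_duality}
Suppose that $K\subset\inte K'$. Then the inclusion maps $Q(M)^\perp$ into $P(M')$. In particular, if it is injective on $H_1$, then
\begin{equation}\label{eq_jump}
p(M)+d(M)=g-q(M)\le p(M'),
\end{equation}
where $g$ is the genus of $M$.
\end{prop}

\begin{proof}
Let $a$ be a $1$-cycle in $W_\ins(0)$ that does not bound in $W'_\ins$. We must find a class in $Q(M)$ that links it.

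Let $\widehat\cK$ and $\widehat W$ be the doubles of $\cK_\ins$ and $W'_\ins$ under the reflection $t\mapsto-t$ of $\R^4$. Then $\widehat\cK$ is compact, $\widehat W$ is open, and $\widehat\cK\subset\widehat W$ by \eqref{eq_avoid}. The map $(x,t)\mapsto(x,|t|)$ retracts $\widehat W$ onto $W'_\ins$, so $a$ does not bound in $\widehat W$.

Choose a compact polyhedron $N$ with $\widehat\cK\subset N\subset\widehat W$. Then $a$ is non-zero in $H_1(N)$. By Alexander duality, some $2$-cycle $Z\subset\R^4\setminus N$ has non-zero linking number with $a$. We may take $Z$ to be polyhedral and transverse to $\{t=0\}$. The $1$-cycle $b=Z\cap\{t=0\}$ bounds $Z\cap\{t\ge0\}$ up to sign, and this chain lies in $W_\out$. So $[b]\in Q(M)$.

Finally, let $S\subset\R^3\times\{0\}$ be a $2$-chain with $\partial S=a$. The intersection number of $S$ with $Z$ in $\R^4$ equals, up to sign, the intersection number of $S$ with $b$ in $\R^3$. Hence $\link(a,b)\ne0$.
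\end{proof}

\begin{prop}\label{prop_parallel}
Let $M$ be a surface of genus $g$.
\begin{enumerate}
\item For all small $s>0$,
\begin{align*}
p(M_{-s})&=p(M),& q(M_{-s})&=g-p(M),\\
q(M_s)&=q(M),& p(M_s)&=g-q(M).
\end{align*}
In particular, $d(M_{\pm s})=0$.
\item If $\|f\|_\infty$ is small enough, then $p(M_f)\ge p(M)$ and $q(M_f)\ge q(M)$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose chains in $\{u<0\}$ that are bounded by a basis of $P(M)$. Their supports are compact, so they lie in $\{u<-s\}$ for small $s>0$. Together with Lemma \ref{lem_mono}, this gives $p(M_{-s})=p(M)$. In the same way, $q(M_s)=q(M)$.

Now apply \eqref{eq_jump} to the pairs $(M_{-s},M)$ and $(M,M_s)$. We obtain
\[
g-q(M_{-s})\le p(M)=p(M_{-s}),\qquad g-q(M_s)=g-q(M)\le p(M_s).
\]
By \eqref{eq_defect}, both inequalities are equalities. This proves (1). If $\|f\|_\infty<s$, then $M_f$ lies between $M_{-s}$ and $M_s$, so (2) follows from (1) and Lemma \ref{lem_mono}.
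\end{proof}

Shrinking doughnuts give a convenient way to produce vanishing classes.

\begin{exmp}\label{ex_doughnut}
Let $\mathbb T$ be a scaled and displaced copy of Angenent's torus \cite{An}, and suppose that $\mathbb T$ is disjoint from $M$. Under MCF, $\mathbb T$ shrinks homothetically to a point. By the avoidance principle, its compact spacetime track, including the final point, is disjoint from $\cM$. Every loop on $\mathbb T$ contracts within this track. So every such loop represents an element of $P(M)$ if $\mathbb T\subset\inte K$, and an element of $Q(M)$ if $\mathbb T\subset\R^3\setminus K$.
\end{exmp}

\section{The homology defect and singularities}\label{s_sing}

\subsection{Singularities of positive genus}

The goal of \S\ref{s_sing}.1 is to prove the following.

\begin{prop}\label{prop_lower}
For every surface $M$ we have $\Gamma(M)\le d(M)$.
\end{prop}

We first find small linked loops near the singularities.

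\begin{lem}\label{lem_loops}
Let $X_1,\dots,X_k\in\cM$ be points $X_i=(x_i,t)$ with the same time $0<t\le T(M)$, and let $0<r<t$. Then there is $\tau\in(t-r,t)$ with the following property. Each ball $B_r(x_i)$ contains $\gamma(X_i)$ loops in $W_\ins(\tau)$ and $\gamma(X_i)$ loops in $W_\out(\tau)$ whose matrix of linking numbers is invertible.
\end{lem}

\begin{proof}
Passing to subsequences $k$ times in Theorem \ref{thm_BK} (2), we find one sequence $\tau_n\uparrow t$ along which the rescalings at all the points $X_i$ converge. Fix $i$, and write $\gamma=\gamma(X_i)$. The limit at $X_i$ has genus at least $\gamma$. So it contains $2\gamma$ simple closed curves with invertible intersection matrix.

For large $n$, smooth convergence gives such curves $c_1,\dots,c_{2\gamma}$ in the regular part of $M(\tau_n)\cap B_r(x_i)$. Push each curve $c_\alpha$ slightly off the surface, to a loop $c_\alpha^-\subset W_\ins(\tau_n)$ and a loop $c_\alpha^+\subset W_\out(\tau_n)$. This is possible by Theorem \ref{thm_BK} (1).

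The Seifert matrix $\Theta_{\alpha\beta}=\link(c_\alpha^-,c_\beta^+)$ satisfies
\[
\Theta_{\alpha\beta}-\Theta_{\beta\alpha}=\pm\,c_\alpha\cdot c_\beta ,
\]
with a sign that depends only on the orientation conventions. So $\Theta-\Theta^{\mathsf T}$ has rank $2\gamma$, and $\Theta$ has rank at least $\gamma$. The rows and columns of an invertible $\gamma\times\gamma$ submatrix of $\Theta$ give the required loops. We take $\tau=\tau_n$ with $n$ large enough for all $i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_lower}]
Let $F$ be a finite set of points of $\cM$ with times in $(0,T(M)]$, and put $N=\sum_{X\in F}\gamma(X)$. It suffices to prove $N\le d(M)$. We will find classes
\[
a_1,\dots,a_N\in Q(M)^\perp,\qquad b_1,\dots,b_N\in P(M)^\perp
\]
such that the matrix $(\link(a_i,b_j))$ is invertible. Then no non-trivial linear combination of the $a_i$ lies in $P(M)$, and \eqref{eq_defect} gives $N\le d(M)$.

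\smallskip
\emph{Construction of the classes.} Choose $2$-chains in $W_\ins$ bounded by a basis of $P(M)$, and $2$-chains in $W_\out$ bounded by a basis of $Q(M)$. Let $C_0$ be the union of their supports. It is a compact set disjoint from $\cM$.

Let $t_1>\dots>t_m$ be the times of the points of $F$, and put $t_{m+1}=0$. We treat these times in this order, starting with the latest. At step $l$ we are given a compact set $C_{l-1}\supset C_0$ disjoint from $\cM$. Choose $r>0$ so small that:
\begin{itemize}
\item $t_l-r>t_{l+1}$;
\item the balls $B_r(x)$ with $(x,t_l)\in F$ are pairwise disjoint;
\item for these $x$, the sets $B_r(x)\times(t_l-r,t_l)$ are disjoint from $C_{l-1}$.
\end{itemize}
Lemma \ref{lem_loops} gives a time $\tau_l\in(t_l-r,t_l)$, and loops $\alpha_i\subset W_\ins(\tau_l)$ and $\beta_i\subset W_\out(\tau_l)$ in these balls. Loops in different balls are unlinked. So the matrix $(\link(\alpha_i,\beta_j))$ of all the loops of step $l$ is invertible.

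By Theorem \ref{thm_white}, there are singular annuli
\[
A_i\subset W_\ins\cap\{t\le\tau_l\},\qquad B_i\subset W_\out\cap\{t\le\tau_l\}
\]
that join $\alpha_i$ and $\beta_i$ to loops at time $0$. Let $a_i$ and $b_i$ be the classes of these loops. Let $C_l$ be the union of $C_{l-1}$ and these annuli. It is again compact and disjoint from $\cM$.

We also cap off $A_i$ and $B_i$ by coning $\alpha_i$ and $\beta_i$ inside their balls, at time $\tau_l$. This gives $2$-chains $\widehat A_i$ and $\widehat B_i$ whose boundaries represent $a_i$ and $b_i$. The caps may meet $\cM$, but they are disjoint from $C_{l-1}$.

\smallskip
\emph{Linking with vanishing classes.} The chain $\widehat A_i$ is disjoint from the chains that we chose for $Q(M)$. Indeed, $A_i$ lies in $W_\ins$, and the cap misses $C_0$. So $a_i\in Q(M)^\perp$ by Lemma \ref{lem_link}. In the same way, $b_i\in P(M)^\perp$.

\smallskip
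\emph{Linking with each other.} If $i$ and $j$ belong to the same step, then Lemma \ref{lem_link}, applied to $A_i$ and $B_j$, gives $\link(a_i,b_j)=\link(\alpha_i,\beta_j)$.

Now let $i$ belong to step $l$, and let $j$ belong to a step $l'<l$. We claim that $\widehat A_i$ and $\widehat B_j$ are disjoint. The annuli $A_i$ and $B_j$ lie on opposite sides of $\cM$. The cap of $\widehat A_i$ misses $B_j$, because $B_j\subset C_{l-1}$. The cap of $\widehat B_j$ lies at time $\tau_{l'}>\tau_l$, whereas $\widehat A_i\subset\{t\le\tau_l\}$. This proves the claim, and so $\link(a_i,b_j)=0$.

Thus $(\link(a_i,b_j))$ is block triangular with invertible diagonal blocks, as required.
\end{proof}

\subsection{Generic surfaces}

We now prove the converse. The idea is to push the closed inside region of the spacetime track into the open one.

\begin{prop}\label{prop_generic}
If $M$ is generic, then $d(M)=0$.
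\end{prop}

\begin{proof}
We claim that each $X\in\cM$ has a relatively open convex neighborhood $U$ in the half-space, and a vector $e\in\R^4$, such that
\begin{equation}\label{eq_push}
Y\in\cK_\ins\cap U,\quad\sigma>0,\quad Y+\sigma e\in U\qquad\Longrightarrow\qquad Y+\sigma e\in W_\ins .
\end{equation}
At a regular point, including a point at time $0$, we take for $e$ the inward spatial normal. At a singular point we use Theorem \ref{thm_mcn}. In the inward case, \eqref{eq_push} holds with $e=-\partial_t$. In the outward case, taking complements gives $K_\ins(t_1)\cap B\subset W_\ins(t_2)$ for $t_1<t_2$, so \eqref{eq_push} holds with $e=\partial_t$. At singular points we may assume that $U\subset\{t>0\}$.

Let $\chi\ge0$ be a smooth function with compact support in $U$ and with $\chi(X)>0$. Consider the flow of the vector field $\chi e$ for positive times. It preserves the half-space and the slice $\{t=0\}$. It fixes the points where $\chi=0$. By \eqref{eq_push}, it maps $\cK_\ins\cap\{\chi>0\}$ into $W_\ins$. In particular, it maps $W_\ins$ into itself.

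Since $\cM$ is compact, finitely many of the sets $\{\chi>0\}$ cover it. Let $\Psi$ be the composition of the corresponding time-one maps. A point of $\cM$ stays fixed until the first map with $\chi>0$ at that point is applied. It then enters $W_\ins$ and remains there. Hence $\Psi(\cK_\ins)\subset W_\ins$.

The sets $\{u\le s\}$ are compact for small $s>0$, and they decrease to $\cK_\ins$ as $s\downarrow0$. Therefore
\[
\Psi(\{u\le s\})\subset W_\ins\qquad\text{for some small }s>0.
\]
Now let $a$ be a cycle in $W_\ins(0)$ that represents a class in $Q(M)^\perp$. By Proposition \ref{prop_duality}, applied to $M$ and $M_s$, the cycle $a$ bounds in $\{u<s\}$. So $\Psi(a)$ bounds in $W_\ins$. The flows above give a homotopy from $a$ to $\Psi(a)$ within $W_\ins(0)$. Hence $[a]\in P(M)$, and $d(M)=0$ by \eqref{eq_defect}.
\end{proof}

Combining Propositions \ref{prop_lower}, \ref{prop_generic} and \ref{prop_parallel} (2), we obtain a homological characterization of genericity.

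\begin{cor}\label{cor_char}
A surface $M$ of genus $g$ is generic if and only if $p(M)+q(M)=g$. The functions $p$ and $q$ are locally constant on the set of generic surfaces.
\end{cor}

\section{Proof of main theorems}\label{s_proof}

\subsection{Proof of Theorem \ref{thm_count}}\label{ss_count}

The region between two members of a monotone family is a product. So the inclusions among their insides, and among their outsides, are isomorphisms on $H_1$. Let $s_1<\dots<s_N$. By \eqref{eq_jump},
\[
p(M^{s_i})+d(M^{s_i})\le p(M^{s_{i+1}})\qquad(1\le i<N),
\]
and also $p(M^{s_N})+d(M^{s_N})\le g$. Adding these inequalities and using Proposition \ref{prop_lower}, we obtain
\[
\sum_{i=1}^N\Gamma(M^{s_i})\le\sum_{i=1}^Nd(M^{s_i})\le g .
\]
This proves the bound. A surface that fattens is non-generic by Theorem \ref{thm_mcn}.

We now show that the bound is sharp. Take $g$ widely separated translates $\mathbb T_1,\dots,\mathbb T_g$ of Angenent's torus, with round core circles $C_1,\dots,C_g$ in a common plane. Join consecutive circles by segments, to form a connected planar graph. For each $i$, place a small Angenent torus $\mathbb T_i'$, disjoint from the graph, so that $C_i$ passes once through its hole.

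Start with a regular neighborhood of the graph which is so thin that it misses every $\mathbb T_i'$. Thicken its first handle until it contains $\mathbb T_1$ in its interior. Then do the same with the second handle, and so on. At each stage, let the rest of the boundary move outward very slowly, so that $\mathbb T_i'$ stays outside until it is the turn of the $i$-th handle. This gives a foliation $\{M^s\}$ by surfaces of genus $g$, and parameters $s_0<\dots<s_g$ such that
\[
\mathbb T_1,\dots,\mathbb T_j\subset\inte K^{s_j},\qquad \mathbb T'_{j+1},\dots,\mathbb T'_g\subset\R^3\setminus K^{s_j}.
\]
The longitudes of $\mathbb T_1,\dots,\mathbb T_j$ are independent in the homology of the inside. The longitudes of $\mathbb T'_{j+1},\dots,\mathbb T'_g$ are independent in the homology of the outside, as one sees by linking them with the $C_i$. By Example \ref{ex_doughnut}, $p(M^{s_j})\ge j$ and $q(M^{s_j})\ge g-j$. By \eqref{eq_defect}, both are equalities.

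So $M^{s_j}$ is generic with $p=j$. By Corollary \ref{cor_char}, each of the $g$ intervals $(s_{j-1},s_j)$ contains a non-generic parameter. By the bound just proved, there are exactly $g$ such parameters. \qed

\subsection{Proof of Theorem \ref{thm_walls}}

For $j=1,\dots,g$, we define subsets of $\cS_g$ by
\[
\mathcal U_j^+=\{p\ge j\},\qquad\mathcal U_j^-=\{g-q<j\},\qquad\cW_j=\{p<j\le g-q\}.
\]
They partition $\cS_g$, because $p\le g-q$. The first two are open by Proposition \ref{prop_parallel} (2), so $\cW_j$ is closed. A surface $M$ lies on exactly $d(M)$ of the sets $\cW_j$. By Corollary \ref{cor_char}, their union is the set of non-generic surfaces. The family in \S\ref{ss_count} passes from $\mathcal U_j^-$ to $\mathcal U_j^+$, so $\cW_j$ is not empty.

Suppose that $K\subset\inte K'$ and that the region between $M$ and $M'$ is a product. By \eqref{eq_jump},
\begin{equation}\label{eq_order}
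M\notin\mathcal U_j^-\quad\Longrightarrow\quad M'\in\mathcal U_j^+ .
\end{equation}
This proves (3). If $M\in\cW_j$, then \eqref{eq_order} shows that $M_s\in\mathcal U_j^+$ and $M_{-s}\in\mathcal U_j^-$ for small $s>0$. This proves (1).

For (2), let $M\in\cW_j$, and choose $\eta$ so that the normal exponential map embeds $M\times[-3\eta,3\eta]$. Let $\|h\|_\infty<\eta$ and $|s|<2\eta$. By \eqref{eq_order}, the graph $M_{h+s}$ lies in $\mathcal U_j^+$ if $s>\|h\|_\infty$, and in $\mathcal U_j^-$ if $s<-\|h\|_\infty$. Since these two sets are open and disjoint, $M_{h+s}\in\cW_j$ for some $s$ with $|s|\le\|h\|_\infty$. By \eqref{eq_order}, there is only one such $s$ in $(-2\eta,2\eta)$. We call it $c(h)$.

If $c(h)-c(h')>\|h-h'\|_\infty$, then $h+c(h)>h'+c(h')$ everywhere. This contradicts \eqref{eq_order}, because both graphs lie in $\cW_j$. Exchanging $h$ and $h'$ completes the proof of the Lipschitz bound. \qed

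\subsection{Proof of Corollaries \ref{cor_sandwich} and \ref{cor_porous}}

In the setting of Corollary \ref{cor_sandwich}, $p(M^s)$ is constant by Corollary \ref{cor_char}. Hence $p(M^0)+q(M^1)=g$. The composition
\[
H_1(\inte K^0)\to H_1(\inte K)\to H_1(\inte K^1)
\]
is an isomorphism, so the first map is injective. In the same way, $H_1(\R^3\setminus K^1)\to H_1(\R^3\setminus K)$ is injective. By Lemma \ref{lem_mono}, $p(M)\ge p(M^0)$ and $q(M)\ge q(M^1)$. Proposition \ref{prop_lower} now gives
\[
\Gamma(M)\le d(M)\le\genus(M)-g .
\]

For Corollary \ref{cor_porous}, Theorem \ref{thm_count} shows that at most $g$ of the parallel surfaces $M_s$ with $|s|\le\eta$ are non-generic. So some open interval $I\subset(-\eta,\eta)$ of length $2\eta/(g+1)$ contains only generic parameters. A smooth function $f:M\to I$ takes its values in a compact subinterval of $I$, and Corollary \ref{cor_sandwich} applies to $M_f$. \qed

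\subsection{Proof of Theorem \ref{thm_morse}}

Choose a Morse-Smale gradient-like vector field for $u_0$. Let $G$ be the union of the descending manifolds of the critical points of index $0$ and $1$. It is a connected graph with $m_0$ vertices and $m_1$ edges, so
\[
\dim H_1(G)=m_1-m_0+1 .
\]
Let $s_1<\dots<s_N$ be regular values, and put $M^i=\{u_0=s_i\}$. The compact region bounded by $M^i$ is $\{u_0\le s_i\}$. Let $G_i\subset G$ be the subgraph that comes from the critical points below the level $s_i$. Since $G$ is a graph, we have inclusions of vector spaces
\[
H_1(G_1)\subset\dots\subset H_1(G_N)\subset H_1(G).
\]
By Morse theory, the map $\pi_i:H_1(G_i)\to H_1(\{u_0<s_i\})$ induced by inclusion is onto. Set
\[
E_i=\pi_i^{-1}\big(P(M^i)\big),\qquad E_i'=\pi_i^{-1}\big(Q(M^i)^\perp\big).
\]
Then $E_i\subset E_i'$ and $\dim(E_i'/E_i)=d(M^i)$, by \eqref{eq_defect}. By Proposition \ref{prop_duality}, $E_i'\subset E_{i+1}$. So these spaces form a single increasing chain in $H_1(G)$, and
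\[
\sum_{i=1}^N\Gamma(M^i)\le\sum_{i=1}^Nd(M^i)\le m_1-m_0+1 .
\]
A level that fattens is either critical or non-generic, so there are only finitely many such levels.

For sharpness, take the foliation of \S\ref{ss_count}, whose leaves bound unknotted handlebodies of genus $g$. Its parameter extends to a Morse function with one minimum and $g$ critical points of index $1$ inside, and with $g$ critical points of index $2$ outside. Here $m_1-m_0+1=g$, and $g$ regular levels are non-generic. \qed

\subsection{Proof of Theorem \ref{thm_knot}}

We first check that a generic flow preserves the knot type of a torus for as long as the torus survives.

\begin{lem}\label{lem_knot}
Let $M$ be a generic torus, and let $t$ be a regular time. Then every component of $M(t)$ of positive genus is a torus that is isotopic to $M$ in $S^3$, by an isotopy that preserves the co-orientation.
\end{lem}

\begin{proof}
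By Theorem \ref{thm_DH} and the paragraph after it, it suffices to examine a single compression. Compressing a sphere, or compressing a torus along an essential curve, produces only spheres.

So suppose that a torus $F$ is compressed along a disk $D$ whose boundary bounds a disk $D'\subset F$. The result is a sphere and a torus, and the torus is $(F\setminus D')\cup D$ with its corner rounded. The connected set $F\setminus D'$ lies on one side of the sphere $D\cup D'$. By Alexander's theorem, the other side is a ball in $S^3$. Pushing $D'$ across this ball onto $D$ gives the required isotopy.
\end{proof}

Now let $M$ be a non-generic torus. We will show that it is not knotted. By Corollary \ref{cor_char}, $p(M)=q(M)=0$. By Proposition \ref{prop_parallel} and Corollary \ref{cor_char}, for small $s>0$ the tori $M_s$ and $M_{-s}$ are generic, and
\[
q(M_s)=0,\qquad p(M_{-s})=0 .
\]

Since $q(M_s)=0$, a generator of the first homology of the outside of $M_s$ does not bound in the outside of its spacetime track. Theorem \ref{thm_CS} gives a regular time $t$, and a disk $D$ outside $M_s(t)$ whose boundary lies on $M_s(t)$. Moreover, $\partial D$ has non-zero linking number with a cycle that is disjoint from $M_s(t)$. So $\partial D$ is homologically non-trivial in $M_s(t)$. It is therefore an essential curve on a component of positive genus, and $D$ lies on the side of this component to which the co-orientation points. By Lemma \ref{lem_knot}, the outside of $M$ in $S^3$ contains a compressing disk.

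The same argument, applied to $M_{-s}$, shows that the inside of $M$ contains a compressing disk. Cutting either side of $M$ along its compressing disk leaves a region of $S^3$ bounded by a sphere, which is a ball. Hence both sides of $M$ are solid tori, and $M$ is not knotted. \qed

\end{document}
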